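# The anisotropic Calderón problem for parabolic equations with time-dependent coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a second-order parabolic operator with smooth coefficients, all depending on space and time, is determined up to its natural gauge by measurements on an arbitrary open set or boundary patch. The underlying manifold is determined too. No geometric, analyticity or symmetry assumption is made, and the dimension and time interval are arbitrary. As a consequence, exterior measurements for $(\partial_t-\operatorname{div}A(x,t)\nabla)^s+q(x,t)$ on two arbitrary open sets determine both $A$ and $q$, up to a change of variables.

## 1. Introduction

### 1.1 Previous results

Lai, Lin and Rüland [LLR] recovered $q$ in $(\partial_t-\Delta)^s+q(x,t)$ from exterior data. Banerjee and Senapati [BS] treated $(\partial_t-\operatorname{div}A(x)\nabla)^s+q(x,t)$, and also a drift, for a *known*, time-independent, Lipschitz matrix $A$. For $q=0$, Lin, Lin and Uhlmann [LLU] reduced the recovery of $A(x)$ to the local parabolic problem. In the fractional elliptic case, a smooth metric is recovered in [FGK+], and a metric together with a potential on a closed manifold in [FKU].

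The recovery of a leading coefficient that depends on time has been open even for the ordinary heat equation.

- For time-independent self-adjoint operators, the problem reduces to Gel'fand's inverse spectral problem [BK, CK, KKLM]. This reduction is unavailable when the coefficients depend on time.
- Time-dependent *lower-order* terms have been recovered for a known static metric that is Euclidean [I] or conformally a product, under conditions on a ray transform. Recent results include [LP, Z].
- For time-dependent *leading* coefficients, the best result we know is due to Feizmohammadi [F]. He recovers scalar $\varrho,\varsigma$ in $\varrho\,\partial_tu=\operatorname{div}(\varsigma\nabla u)$ from full boundary data, assuming that the metric $(\varrho/\varsigma)\,dx^2$ is simple at every time, and deduces a two-dimensional anisotropic version. The problem without simplicity, and the anisotropic problem for $n\ge3$, are left open there.

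We solve these problems for smooth coefficients.

### 1.2 Results

Let $I=(0,T)$. For $j=1,2$, let $M_j$ be a compact connected smooth manifold of dimension $n\ge1$, with possibly empty boundary and interior $M_j^\circ$. Let
$$P_j=\partial_t-\Delta_{g_j(t)}+\mathsf b_j(x,t)\cdot\nabla+\mathsf c_j(x,t),$$
where the metric, vector field and potential are real and smooth on $M_j\times[0,T]$.

An *equivalence* consists of a diffeomorphism $\Psi(x,t)=(\Psi_t(x),t)$ from $M_1\times I$ onto $M_2\times I$ and a smooth function $\kappa>0$ such that
$$P_1(\kappa\,u\circ\Psi)=\kappa\,(P_2u)\circ\Psi\quad\text{for all smooth }u.\tag{1.1}$$
In particular, $g_1(t)=\Psi_t^*g_2(t)$. Let $u_j^f$ solve $P_ju=f$ with zero initial and Dirichlet data.

**Theorem 1.** *Let $O$ be a nonempty open subset of both $M_1^\circ$ and $M_2^\circ$. Suppose that $u_1^f=u_2^f$ on $O\times I$ for all $f\in C_c^\infty(O\times I)$. Then there is an equivalence with $\Psi=\mathrm{id}$ and $\kappa=1$ on $O\times I$.*

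Next let $\Gamma$ be a nonempty open subset of both boundaries. For $f\in C_c^\infty(\Gamma\times I)$, solve $P_ju=0$ with zero initial value and boundary value $f$. Set $\Lambda_jf=\partial_\nu u|_{\Gamma\times I}$, where $\nu$ is the outward unit normal for $g_j(t)$.

**Theorem 2.** *Suppose that $\Lambda_1=\omega\Lambda_2$ for a smooth positive function $\omega$ on $\Gamma\times I$. Then $\omega=1$, and there is an equivalence with $\Psi=\mathrm{id}$, $\kappa=1$ and $\partial_\nu\kappa=0$ on $\Gamma\times I$.*

Such equivalences preserve the data, so both conclusions are optimal. The factor $\omega$ allows the heat flux to be measured in place of the normal derivative.

**Corollary 3.** *For smooth coefficients, temperature and flux measurements on any $\Gamma\times I$ determine:*

*(a) the family $g(t)$ in $\partial_t-\Delta_{g(t)}$, up to one time-independent diffeomorphism fixing $\Gamma$;*

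*(b) the symmetric positive matrix $A(x,t)$ in $\partial_t-\operatorname{div}A\nabla$ on a smooth bounded domain, up to one time-independent volume-preserving diffeomorphism fixing $\Gamma$;*

*(c) both positive functions $\varrho(x,t),\varsigma(x,t)$ in $\varrho\,\partial_t-\operatorname{div}\varsigma\nabla$ on a smooth bounded domain in $\mathbb R^n$, $n\ge2$.*

For the fractional problem, let $0<s<1$. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain with connected exterior $\Omega_e=\mathbb R^n\setminus\overline\Omega$. Let $A_j(x,t)$ be real, symmetric and uniformly elliptic on $\mathbb R^{n+1}$, and bounded with all derivatives. Put $\mathcal H_j=\partial_t-\operatorname{div}A_j\nabla$. For real $q_j\in L^\infty(\Omega\times I)$, consider
$$(\mathcal H_j^s+q_j)u_j=0\ \text{ in }\Omega\times I,\qquad u_j=f\ \text{ in }\Omega_e\times I,\qquad u_j=0\ \text{ for }t\le0.\tag{1.2}$$
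This problem is always well posed (§7).

**Theorem 4.** *Let $W_1,W_2\subset\Omega_e$ be nonempty open sets, possibly disjoint, and let $A_1=A_2$ on $\Omega_e\times I$. Suppose that $\mathcal H_1^su_1=\mathcal H_2^su_2$ on $W_2\times I$ for all $f\in C_c^\infty(W_1\times I)$. Then there is a volume-preserving diffeomorphism $\Psi$ of $\mathbb R^n$, equal to the identity on $\Omega_e$, such that for $t\in I$*
$$A_2(\Psi(x),t)=D\Psi(x)\,A_1(x,t)\,D\Psi(x)^{\mathsf T},\qquad q_2(\Psi(x),t)=q_1(x,t)\ \text{ a.e.}$$

### 1.3 Method and credit

The overall scheme comes from the recent solution of the smooth elliptic anisotropic Calderón problem by OpenAI [O]. One studies a mixed kernel that solves one equation in each variable. One then continues equality of the coefficients across a hypersurface by a bootstrap with superlinear gain. Points are identified through the values of solutions, as in [LLS, O]. We use no result of [O], and its analytic core, a spherical-harmonic estimate for elliptic equations, has no counterpart here.

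There are three new ingredients.

1. Null controllability produces a mixed *heat* kernel globally, with growth $e^{C/(t-s)}$ (§2).
2. A weighted estimate for the *pair* of equations confines this growth to an arbitrarily thin tube around the diagonal, at polynomial cost. It requires no convexity of the hypersurface (§3).
3. A descent through the symbol of an approximate intertwining operator overcomes any polynomial loss (§4).

## 2. The mixed heat kernel

In §§2–6 we write $\mathbf x=(x,t)$, $\mathbf y=(y,s)$, $h=t-s$ and $a_j=g_j^{-1}$. Let $U_j(t,s)$ be the Dirichlet propagator and $K_j(\mathbf x;\mathbf y)$ its kernel. Kernels are densities in $y$, on which the transpose $P_j^{\mathsf t}$ acts.

Besides parabolic regularity, the maximum principle and basic semiclassical calculus [Zw, Chs. 4–5], we use three standard facts.

**(UC) Unique continuation** [Mi, SS]. Suppose a solution of $P_ju=0$ or $P_j^{\mathsf t}u=0$ in an open set vanishes near a point. Then it vanishes near every point joined to that point by a path in the open set at constant time. Extension by zero gives the corresponding statement for vanishing lateral Cauchy data.

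**(G) Gaussian bound.** In a time-preserving chart around an interior point $0$ with $a_j(0)=\mathrm{Id}$,
$$|K_j(\mathbf x;\mathbf y)|\le Ch^{-n/2}e^{-|x-y|^2/(8h)}\quad\text{for }\mathbf x,\mathbf y\text{ near }0.$$
Indeed, let $\phi$ be 1-Lipschitz for the metric at the central time. At nearby times, the energy estimate gives $\|e^{k\phi}U_je^{-k\phi}\|_{L^2\to L^2}\le Ce^{(1.1k^2+C)h}$. Optimizing in $k$ and applying interior estimates gives (G). This is Davies' method.

**(NC) Controllability** [FI, FZ]. For $0<s<t<T$ and $\phi\in L^2(M_j)$, there is $f\in L^2(O\times(s,t))$ with
$$u_j^f(t)=U_j(t,s)\phi,\qquad \|f\|\le Ce^{C/h}\|\phi\|.$$
This is dual to the Fursikov–Imanuvilov Carleman estimate, which allows time-dependent principal coefficients. Its proof, a pointwise computation followed by integration by parts, applies unchanged on a manifold. The cost $e^{C/h}$ comes from the time factor $Ch/((t'-s)(t-t'))$, $s<t'<t$, in the weight.

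**Lemma 2.1.** *Let $t_0\in I$. Arbitrary finite spatial jets at finitely many points of $M_j^\circ$ are attained by $u_j^f(\cdot,t_0)$ for some $f\in C_c^\infty(O\times(0,t_0))$.*

*Proof.* Otherwise a nonzero distribution $\mu$ supported at these points annihilates all $u_j^f(t_0)$. Then $v(s)=U_j(t_0,s)^{\mathsf t}\mu$ solves $P_j^{\mathsf t}v=0$ for $s<t_0$ and vanishes on $O\times(0,t_0)$. By (UC), $v=0$. But $v(s)\to\mu$ as $s\uparrow t_0$, a contradiction. ∎

**Lemma 2.2.** *Under the hypothesis of Theorem 1, there is a smooth kernel $K(\mathbf x;\mathbf y)$, for $x\in M_1$, $y\in M_2$ and $0<s<t<T$, such that*
$$P_{1,\mathbf x}K=0,\qquad P^{\mathsf t}_{2,\mathbf y}K=0,\qquad |K|\le Ce^{C_0/h}.\tag{2.1}$$
*Moreover, $K=K_2$ if $x\in O$, and $K=K_1$ if $y\in O$.*

*Proof.* By density, the hypothesis holds for $L^2$ sources. Suppose that $f\in L^2(O\times(0,t))$ and $u_2^f(t)=0$. Then $u_2^f$ vanishes after time $t$, so $u_1^f=0$ on $O\times(t,T)$. By (UC) and continuity, $u_1^f(t)=0$. Hence $J(t):u_2^f(t)\mapsto u_1^f(t)$ is a well-defined linear map.

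By (NC), the operator $\mathcal M(t,s)=J(t)U_2(t,s)$ is defined on $L^2(M_2)$ and has norm at most $Ce^{C/h}$. The definition gives
$$\mathcal M(t,s)=U_1(t,t')\,\mathcal M(t',s')\,U_2(s',s),\qquad s<s'<t'<t.$$
Thus its kernel $K$ is smooth and satisfies (2.1).

Since $J(t)$ preserves restrictions to $O$, we have $K=K_2$ for $x\in O$. For $f\in C_c^\infty(O\times(0,t))$ we have $\int\mathcal M(t,s)f(s)\,ds=J(t)u_2^f(t)=u_1^f(t)$. This gives $K=K_1$ for $y\in O$. ∎

## 3. The local theorem and the weighted estimate

Identify neighbourhoods of two interior points of $M_1\times I$ and $M_2\times I$, at the same time, with a neighbourhood of $0\in\mathbb R^{n+1}$. The charts preserve time, up to a common translation. We also allow conjugation of $P_j$ by a positive function, and transform $K_j$ accordingly.

**Theorem 3.1.** *Let $\rho$ be smooth, with $\rho(0)=0$ and $d_x\rho(0)\ne0$, and put $\mathcal K=\{\rho<0\}$. Assume the following near $0$.*

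*(i) $P_1=P_2$ on $\mathcal K$.*

*(ii) A smooth real kernel $K$ on $\{s<t\}$ satisfies (2.1), equals $K_2$ when $\mathbf x\in\mathcal K$, and equals $K_1$ when $\mathbf y\in\mathcal K$.*

*(iii) There are common solutions $u^0,\dots,u^n$ of $P_1u=P_2u=0$ whose spatial 1-jets at $0$ are linearly independent.*

*Then $P_1=P_2$ near $0$.*

The proof occupies §§3–4.

### 3.1 Coordinates and weights

Multiply $\rho$ by a positive constant and complete it to coordinates $(\rho,x',t)$ in which $a_j(0)=\mathrm{Id}$. Then replace the first coordinate by $x_1=\rho-\lambda\rho^2+|x'|^2+t^2$. Near $0$ we have
$$\mathcal K=\{x_1<|x'|^2+t^2\},\qquad a_j(0)=\mathrm{Id},\qquad -\operatorname{Hess}_{g_j(t)}x_1\ge\lambda\,dx_1^2-C_\rho|dx|^2,\tag{3.1}$$
where $C_\rho\ge1$ is independent of $\lambda$.

We shall fix a large absolute integer $L\ge4$, then $\lambda$ large in terms of $C_\rho$, and then a small $d>0$. Put
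$$Q_d=\{|x|<d,\ |t|<d\},\qquad \delta=d^2/16,\qquad \mathcal Z=\{(\mathbf x,\mathbf y)\in Q_d^2:s<t\}.$$

Let $F$ be a fixed smooth function near $0$ that vanishes on $\mathcal K$. For small $\tau$, its restriction to $\{x_1\le\tau\}$ is supported in the small lens $\{|x'|^2+t^2\le x_1\le\tau\}$. The Landau–Kolmogorov interpolation inequality on a half-space therefore gives
$$\|F\|_{C^j(x_1\le\tau)}\le C_{F,j,\theta}\,\|F\|_{C^0(x_1\le\tau)}^{\theta},\qquad 0<\theta<1,\tag{3.2}$$
uniformly for small $\tau$.

Let $\mathsf D(\tau)$ be the supremum of the absolute values of the coefficients of $P_1-P_2$ on $\{x_1\le\tau\}$. Since $\mathsf D(\tau)=O(\tau^\infty)$, we may take $d$ so small that $\mathsf D(2e)\le e^{2L}$ for $0<e\le\delta$. For $0\le\sigma\le\delta/4$ and $0<\epsilon\le\delta$, consider the hypothesis
$$H(\sigma,\epsilon):\qquad \mathsf D(\sigma+e)\le e^{2L}\quad\text{for all }e\in[\epsilon,\delta].$$
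It holds whenever $\epsilon\ge\sigma$. Our aim is to prove it for one $\sigma>0$ and every $\epsilon$.

On $\mathcal Z$ use the variables $X=x+y$, $z=x-y$, $S=t+s$ and $h$. Write $X_\sigma=X_1-2\sigma$. For $0<\epsilon\le2\delta$, define
$$\psi=X_\sigma+\sqrt{X_\sigma^2+\epsilon^2},\qquad m=m_\epsilon=(C_0+1)\delta^{-2L}\psi^L,$$
$$\ell=\frac m{m'}=\frac{\sqrt{X_\sigma^2+\epsilon^2}}L,\qquad \Phi_\epsilon=\frac{|z|^2}{8h}-\frac{m_\epsilon}h .$$
Primes on $m$ and $\ell$ denote $X_1$-derivatives. Elementary calculation gives
$$\begin{gathered}\max(\epsilon^2,2X_\sigma)\le\psi\le2L\ell,\qquad \ell\le d,\qquad|\ell'|\le1/L,\\ |m^{(j)}|\le C_j\ell^{-j}m,\qquad m_\epsilon\le m_{2\epsilon}\le4^Lm_\epsilon .\end{gathered}\tag{3.3}$$

If $H(\sigma,\epsilon)$ holds, $X_1\le2\delta$ and $|t|<d$, then
$$|\partial^j(a_1-a_2)(X/2,t)|\le C_j\sqrt m\qquad(j\ge0),\tag{3.4}$$
with $C_j$ independent of $d,\sigma,\epsilon$. To see this, take $e=\max(\epsilon,X_\sigma/2)$. Then $X_1/2\le\sigma+e$ and $e^2\le\psi$, so (3.2) with $\theta=1/2$ applies.

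**Proposition 3.2.** *There are $C,\nu$, independent of $\sigma$ and $\epsilon$, such that $H(\sigma,\epsilon)$ implies*
$$|K(\mathbf x;\mathbf y)|\le C(\epsilon h)^{-\nu}e^{-\Phi_\epsilon},\qquad \mathbf x,\mathbf y\in Q_{d/2},\ s<t.$$
*Each derivative of $K$ satisfies a bound of the same form, with its own $C$ and $\nu$.*

For the proof we regularize the weight. Fix a smooth $G_1$ with $G_1(\tau)=\tau$ for $\tau\le1$, $1\le G_1'\le4^L$, and $G_1'=4^L$ for $\tau\ge2$. For $R\ge1$, set
$$G(\tau)=R\,G_1(\tau/R),\qquad \Phi=\frac{|z|^2}{8h}-G(m/h).$$
Then $\Phi\le\Phi_\epsilon$, $\Phi\le\Phi_{2\epsilon}+C_R$, and $\Phi\to\Phi_\epsilon$ pointwise as $R\to\infty$. Also $|G^{(j)}(\tau)|\le C_j\tau^{1-j}$, uniformly in $R$.

We assume $H(\sigma,\epsilon)$ for the rest of §3.

### 3.2 Positivity of a Poisson bracket

In this subsection, the time variables in $a_1$ and $a_2$ are frozen at a common value in $(-d,d)$. The leading symbols of $e^\Phi P_1e^{-\Phi}$ and $e^\Phi P_2^{\mathsf t}e^{-\Phi}$ are
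$$\pi_1=i\xi_t-\Phi_t-h^{-2}a_1(x)\alpha\cdot\alpha,\qquad \pi_2=-i\xi_s+\Phi_s-h^{-2}a_2(y)\beta\cdot\beta,$$
where $\alpha=h(i\xi_x-\nabla_x\Phi)$ and $\beta=h(i\xi_y-\nabla_y\Phi)$. The dot product is complex bilinear. Put
$$\mathsf e=\tfrac12(\pi_1-\pi_2),\qquad \mathsf f=\tfrac12(\pi_1+\pi_2),\qquad p=m\,G'(m/h)/\ell.$$

**Lemma 3.3.** *Consider a point of phase space over $\mathcal Z\cap\{X_1\le2\delta\}$ at which $h^2\operatorname{Re}\mathsf f\le m$. There is a number $b\in\mathbb C$ with $|b|^2\le Cp/\ell$ such that $\mathsf q=\mathsf e+b\,\mathsf f$ satisfies, at this point,*
$$\frac1{2i}\{\bar{\mathsf q},\mathsf q\}\ge\frac{p^2}{2h^3}.$$

*Proof.* In this proof, $C$ and $c$ are absolute constants. Constants in $O(\cdot)$ may depend on the coefficients and on $\lambda$, but not on $d$.

*Sizes.* Let $\mu^2=p^2+p\ell$. We have $m\le p\ell$, and
$$\operatorname{Re}\alpha=pe_1-z/4,\qquad \operatorname{Re}\beta=pe_1+z/4,$$
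$$h^2\operatorname{Re}\mathsf f=\tfrac18|z|^2-p\ell-\tfrac12\operatorname{Re}(a_1\alpha\cdot\alpha+a_2\beta\cdot\beta).$$
Since $a_j=\mathrm{Id}+O(d)$, the hypothesis gives $|z|+|\alpha|+|\beta|\le C\mu$.

Let $\Gamma_j$ denote the Christoffel symbols of $g_j$, and put
$$\gamma=|z|+|a_1(x)-a_2(y)|+|\Gamma_1(x)-\Gamma_2(y)|.$$
Then $\gamma=O(d)$, and (3.4) gives $\gamma=O(\mu)$. If $p\le\ell$, then $\mu^2\le2dp$. If $p\ge\ell$, then $\mu\le2p$. In both cases,
$$\gamma\mu=O(dp).\tag{3.5}$$

*Choice of $b$.* Define scalars $w,\zeta$ by $(a_1\alpha)_1=w+\zeta$ and $(a_2\beta)_1=w-\zeta$. Using (3.5),
$$\operatorname{Re}w=p\,(1+O(d)),\qquad \operatorname{Re}\zeta=-z_1/4+O(d\mu).$$
Take
$$W=w+\ell/2,\qquad b=-\zeta/W.$$
Since $\operatorname{Re}W\ge(p+\ell)/2$, we have $|b|\le Cp/\mu$. In particular,
$$|b|\le C,\qquad |b|^2\le Cp/\ell,\qquad p\ell|b|^2\le Cp^2.$$

*The bracket.* Computing in normal coordinates for $g_1$ and $g_2$ gives
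$$\frac1{2i}\{\bar{\mathsf q},\mathsf q\}=\operatorname{Hess}\Phi(Z,\bar Z).$$
The Hessian is that of $g_1\oplus g_2\oplus dt^2\oplus ds^2$, and
$$Z=h^{-1}(V_x\cdot\partial_x+V_y\cdot\partial_y)-\tfrac{1+b}2\partial_t+\tfrac{b-1}2\partial_s,$$
$$V_x=(1+b)a_1\alpha,\qquad V_y=(b-1)a_2\beta.$$
We have $Zh=-b$ and $hZX_1=2\zeta+2bw=-\ell b$. Hence $Z(m/h)=0$. Writing $G(m/h)$ as a function of $\log m-\log h$, we see that only the first derivative of that function contributes. With $Y=V_x-V_y+bz$, we obtain
$$h^3\operatorname{Hess}\Phi(Z,\bar Z)=\tfrac14|Y|^2-(1-\ell')p\ell|b|^2+p\mathcal R_1+\mathcal R_2,\tag{3.6}$$
where
$$\mathcal R_1=-\operatorname{Hess}_{g_1}x_1(V_x,\bar V_x)-\operatorname{Hess}_{g_2}y_1(V_y,\bar V_y),$$
$$\mathcal R_2=-\tfrac14z\cdot\big(\Gamma_1(V_x,\bar V_x)-\Gamma_2(V_y,\bar V_y)\big).$$

*The main term.* The first component of $Y$ satisfies
$$\tfrac12Y_1=w+b\zeta+\tfrac12bz_1=w-b\bar\zeta+O(dp)=w+|b|^2\,\overline W+O(dp).$$
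Taking real parts gives
$$\tfrac14|Y|^2\ge\big(p(1-O(d))+\tfrac12\ell|b|^2\big)^2\ge(1-O(d))\,(p^2+p\ell|b|^2).\tag{3.7}$$
The term $p\ell|b|^2$ here cancels the negative term in (3.6), up to an error $(C/L+O(d))p^2$.

*The remainders.* By (3.5) and $|bz|\le Cp$,
$$\mathcal R_2=O\big(|z|\mu|V_x-V_y|+|z|\gamma\mu^2\big)=O(d)\,(|Y|^2+p^2).$$
By (3.1),
$$\mathcal R_1\ge\lambda|(V_x)_1|^2-CC_\rho\mu^2.$$
Fix $p_0>0$ small in terms of $C_\rho$, and take $d\ll p_0$.

If $p\le p_0$, then $p\mathcal R_1\ge-CC_\rho p^2(p+\ell)\ge-p^2/4$.

If $p\ge p_0$, then $\mu\le2p$, $|W|\le Cp$ and $\operatorname{Re}(w\pm\zeta)\ge p/2$. Thus
$$|(V_x)_1|=\frac{|w-\zeta+\ell/2|\,|w+\zeta|}{|W|}\ge cp,$$
and $\mathcal R_1\ge0$ if $\lambda$ is a large multiple of $C_\rho$.

Altogether, (3.6) is at least $(3/4-C/L-O(d))p^2\ge p^2/2$. ∎

The numbers $L,\lambda,d$ are now fixed. Subsequent constants may depend on them, but not on $\sigma,\epsilon,R$.

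### 3.3 A local smallness estimate

For $N\ge1$, let
$$\mathcal B_N=\{(\mathbf x,\mathbf y)\in\mathcal Z:\ \mathbf x,\mathbf y\notin\mathcal K,\ X_1\le\delta,\ m\ge Nh\}.$$
On this set, $0\le x_1,y_1\le\delta$ and $|x'|,|y'|,|t|,|s|\le d/4$. Consider the metric
$$\frac{|dX|^2}{\ell^2}+\frac{|dz|^2}{m}+\frac{m\,dS^2}{h^2\ell^2}+\frac{dh^2}{h^2}.\tag{3.8}$$
For $\mathbf p\in\mathcal B_N$, let $B(\mathbf p)$ and $2B(\mathbf p)$ be the balls of radii $c_0$ and $2c_0$ for this metric frozen at $\mathbf p$. By (3.3), we can fix $c_0>0$ so that $2B(\mathbf p)\subset\mathcal Z\cap\{X_1<2\delta\}$, and so that $\ell,m,h$ vary by at most a factor $2$ on $2B(\mathbf p)$.

**Lemma 3.4.** *For each $\eta>0$ there is $N$, independent of $\sigma,\epsilon,R$, such that*
$$\|e^\Phi K\|_{L^2(B(\mathbf p))}\le\eta\,\|e^\Phi K\|_{L^2(2B(\mathbf p))}\qquad\text{for all }\mathbf p\in\mathcal B_N.$$

*Proof.* Suppose the estimate fails along a sequence of parameters and centres with $\hbar:=h_0/m_0\to0$. The subscript $0$ denotes the value at the centre.

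*Step 1: rescaling.* Put $r=\sqrt{m_0}$ and $\vartheta=r/\ell_0$. By (3.3), $\vartheta$ is bounded. Use the variables
$$\tilde X=\frac{X-X_0}{\ell_0},\qquad \tilde z=\frac zr,\qquad \tilde S=\frac{\vartheta(S-S_0)}{h_0},\qquad \tilde h=\frac h{h_0}.$$
The balls become Euclidean balls of fixed size. The weight becomes
$$\hbar\Phi=\frac{|\tilde z|^2}{8\tilde h}-\varphi(\tilde X_1,\tilde h),$$
with $\varphi$ bounded in $C^\infty$. Writing $a[D]=aD\cdot D$, we have
$$\tfrac12\hbar^2r^2(P_1+P_2^{\mathsf t})=\hbar\partial_{\tilde h}-\tfrac{\hbar^2}2\big(a_1[\vartheta\nabla_{\tilde X}+\nabla_{\tilde z}]+a_2[\vartheta\nabla_{\tilde X}-\nabla_{\tilde z}]\big)+\cdots,$$
$$\begin{aligned}\tfrac12\hbar^2r\ell_0(P_1-P_2^{\mathsf t})={}&\hbar\partial_{\tilde S}-\hbar^2(a_1+a_2)\nabla_{\tilde X}\cdot\nabla_{\tilde z}\\&-\frac{\hbar^2}{2\vartheta}\big((a_1-a_2)[\vartheta\nabla_{\tilde X}]+(a_1-a_2)[\nabla_{\tilde z}]\big)+\cdots.\end{aligned}$$
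Here $a_1=a_1(\mathbf x)$ and $a_2=a_2(\mathbf y)$. The dots are $\hbar^2$ times combinations of $\vartheta\nabla_{\tilde X}$, $\nabla_{\tilde z}$ and $1$, with coefficients bounded in $C^\infty$.

Let $F$ and $E$, respectively, be these two operators conjugated by $e^\Phi$. Let $v$ be the multiple of $e^\Phi K$ with $\|v\|_{L^2(2B)}=1$ in the new variables. Then $Fv=Ev=0$ and $\|v\|_{L^2(B)}\ge\eta$. Take a fixed real cutoff $\chi\in C_c^\infty(2B)$ equal to $1$ on $B$.

*Step 2: compactness of the coefficients.* For real $w\in C_c^\infty(2B)$, integration by parts gives
$$\|\hbar\nabla_{\tilde z}w\|^2+\vartheta^2\|\hbar\nabla_{\tilde X}w\|^2+\|\tilde zw\|^2\le C\langle Fw,w\rangle+C\|w\|^2.\tag{3.9}$$
The third term is controlled because the zeroth-order part of $\operatorname{Re}F$ is at least
$$\Big(\frac18-\frac{1+O(d)}{16}\Big)\frac{|\tilde z|^2}{\tilde h^2}-C.$$
Another integration by parts gives
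$$\langle F\chi v,\chi v\rangle=\langle[F,\chi]v,\chi v\rangle=O(\hbar)(1+\|\tilde z\chi v\|).$$
Hence $\|\tilde z\chi v\|\le C$. Since $\|\chi v\|\ge\eta$, the centres $\tilde z_0$ remain bounded.

By (3.4) and Taylor's formula about the midpoint of $\mathbf x$ and $\mathbf y$, the coefficient $(a_1(\mathbf x)-a_2(\mathbf y))/\vartheta$ is now bounded in $C^\infty(2B)$. Moreover, $t,s=S_0/2+O(\hbar r\ell_0)$. Freezing both times in the $a_j$ at $S_0/2$ therefore changes the rescaled coefficients by $O(\hbar)$ in $C^\infty$.

Translate the balls to a common centre. After passing to a subsequence, $\vartheta$ converges, and the coefficients of the semiclassical operators $E,F$ converge in $C^\infty$.

*Step 3: a quasimode with nonzero mass.* Let $D$ be the spatial derivative in $(\tilde X,\tilde z)$, and let $H^k_\hbar$ denote the corresponding semiclassical Sobolev spaces. Choose $\chi_1\in C_c^\infty(2B)$ equal to $1$ near $\operatorname{supp}\chi$, and put
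$$w=\chi_1\langle\hbar D\rangle^{-1}\chi v.$$
The time derivatives in $E,F$ have constant coefficients, and their spatial parts have order two. Thus their commutators with $\chi$ are $O(\hbar):L^2\to H_\hbar^{-1}$, and their commutators with $\chi_1\langle\hbar D\rangle^{-1}$ are $O(\hbar):L^2\to L^2$. It follows that
$$\|Ew\|+\|Fw\|=O(\hbar),\qquad \eta/2\le\|w\|_{H^1_\hbar}\le C.\tag{3.10}$$

We claim that $\|w\|$ is bounded below. If $\lim\vartheta>0$, this follows from (3.9) and (3.10).

Suppose instead that $\vartheta\to0$. Then $r\to0$, and $a_1+a_2$ tends to a positive matrix $a(\tilde X)$. Since $E$ is real, $E-E^*$ has order one, while $E+E^*$ contains no time derivative. Hence $\hbar^{-1}[E^*,E]$ is a spatial semiclassical differential operator of order two with convergent coefficients.

Let $\xi,\xi'$ be dual to $\tilde X,\tilde z$. The terms containing $\xi$ in the limiting symbol of $E$ are
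$$a\xi\cdot\xi'+i\,a\xi\cdot\tilde z/(4\tilde h).$$
Consequently, the part of the limiting symbol of $\hbar^{-1}[E^*,E]$ that is quadratic in $\xi$ equals $|a\xi|^2/(2\tilde h)$. Since $\langle[E^*,E]w,w\rangle\le\|Ew\|^2=O(\hbar^2)$, integration by parts yields
$$\|\hbar\nabla_{\tilde X}w\|^2\le C\big(\|w\|^2+\|\hbar\nabla_{\tilde z}w\|^2\big)+o(1).$$
Together with (3.9) and (3.10), this proves the claim.

*Step 4: contradiction.* Let $\mathfrak m$ be a semiclassical defect measure of $w$ in the spatial frequencies, with the two times treated as parameters. The sequence has fixed compact support, is bounded in $H^1_\hbar$, and does not tend to zero in $L^2$. Thus $\mathfrak m\ne0$.

For a real compactly supported symbol $\phi$, put $w_\phi=\operatorname{Op}_\hbar(\phi)w$. Then $Ew_\phi$ and $Fw_\phi$ are $O(\hbar)$ in $L^2$. Let $\mathsf e_\infty,\mathsf f_\infty$ be the limiting symbols. From $\operatorname{Re}\langle Fw_\phi,w_\phi\rangle\to0$ we get $\operatorname{Re}\mathsf f_\infty=0$ on $\operatorname{supp}\mathfrak m$.

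For any constant $\tilde b\in\mathbb C$, the operator $Q=E+\tilde bF$ satisfies
$$\hbar^{-1}\langle[Q^*,Q]w_\phi,w_\phi\rangle\le\hbar^{-1}\|Qw_\phi\|^2\to0.$$
Since $\phi$ is arbitrary,
$$\frac1{2i}\big\{\overline{\mathsf e_\infty+\tilde b\mathsf f_\infty},\ \mathsf e_\infty+\tilde b\mathsf f_\infty\big\}\le0\quad\text{on }\operatorname{supp}\mathfrak m,\text{ for every }\tilde b.\tag{3.11}$$
Neither this bracket nor $\operatorname{Re}\mathsf f_\infty$ involves the time frequencies.

Fix a point of $\operatorname{supp}\mathfrak m$. At the corresponding points in the original variables, $h^2\operatorname{Re}\mathsf f=o(m)$, so Lemma 3.3 supplies numbers $b$. The rescaled symbols are $\hbar^2r\ell_0\mathsf e$ and $\hbar^2r^2\mathsf f$, so $b$ corresponds to $\tilde b=b/\vartheta$. These numbers are bounded, because $p\asymp r^2/\ell_0$. The rescaled bracket is at least
$$\hbar^{-1}(\hbar^2r\ell_0)^2\,\frac{p^2}{2h^3}\ge c>0,$$
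because $h\asymp\hbar r^2$. A convergent subsequence of the $\tilde b$ contradicts (3.11). ∎

### 3.4 Proof of Proposition 3.2

The metric (3.8) is slowly varying, uniformly in the parameters. A Vitali argument covers $\mathcal B_N$ by balls $B(\mathbf p_i)$, $\mathbf p_i\in\mathcal B_N$, whose doubles have overlap bounded independently of $N,\sigma,\epsilon$. By Lemma 3.4, we may fix $N$ so that
$$\int_{\mathcal B_N}e^{2\Phi}K^2\le\frac12\int_{\mathcal Z}e^{2\Phi}K^2.$$

Put $\mathcal I_\epsilon=\int_{\mathcal Z}e^{2\Phi_\epsilon}K^2$, and suppose that $\mathcal I_{2\epsilon}<\infty$. Then the integrals above are finite, since $\Phi\le\Phi_{2\epsilon}+C_R$. Absorbing and letting $R\to\infty$ gives
$$\mathcal I_\epsilon\le2\int_{\mathcal Z\setminus\mathcal B_N}e^{2\Phi_\epsilon}K^2.$$
At each point of $\mathcal Z\setminus\mathcal B_N$, one of the following holds.

- One of $\mathbf x,\mathbf y$ lies in $\mathcal K$. By (ii), (G) and $m\ge\epsilon^{2L}$, the integrand is at most $Ch^{-n}e^{-2m/h}\le C\epsilon^{-2Ln}$.
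- $X_1>\delta$. Then $m\ge C_0+1$, and the integrand is bounded by (2.1).
- $m<Nh$. Then $\Phi_\epsilon\le\Phi_{2\epsilon}+4^LN$.

Therefore
$$\mathcal I_\epsilon\le C\,\mathcal I_{2\epsilon}+C\epsilon^{-2Ln}.$$
For $\delta\le\epsilon\le2\delta$, we have $m_\epsilon\ge C_0+1$ everywhere, so $\mathcal I_\epsilon\le C$. Also, $H(\sigma,\epsilon)$ implies $H(\sigma,\epsilon')$ for $\epsilon\le\epsilon'\le\delta$. Iterating over $O(\log(1/\epsilon))$ dyadic scales gives $\mathcal I_\epsilon\le C\epsilon^{-C}$.

Finally, apply interior parabolic estimates in $\mathbf x$ and in $\mathbf y$, on cylinders of spatial radius $h/4$ and duration $(h/4)^2$. The oscillation of $\Phi_\epsilon$ on their product is uniformly bounded. This gives the pointwise estimates. ∎

## 4. Proof of Theorem 3.1

Let $\nu$ be the exponent for $K$ itself in Proposition 3.2. Fix an integer $k\ge4L+3\nu+1$.

By Lemma 2.1, there is a finite-dimensional space $V$ of solutions of $P_2u=0$ near $0$, containing $u^0,\dots,u^n$, on which the spatial $(k+2)$-jet at $0$ is a bijection onto the space of all such jets. The same holds at nearby points.

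We next choose $\delta_1>0$ small, and finally $\sigma\ll\delta_1^2$. Constants below may depend on $V$ and $\delta_1$, but not on $\sigma$ or $\epsilon$.

**Step 1: transfer of solutions.** Extend $K$ by zero to $s\ge t$. The hypothesis $H(0,\delta_1)$ holds, and its weight satisfies $m\le C\delta_1^L\le\delta_1^2/64$ on $Q_{2\delta_1}^2$. By Proposition 3.2, the extended kernel is smooth there wherever $|z|>\delta_1/2$.

Choose $\chi\in C_c^\infty(Q_{2\delta_1})$ equal to $1$ on $Q_{\delta_1}$. For $u\in V$, define
$$\mathcal Tu(\mathbf x)=\int K(\mathbf x;\mathbf y)\,P_2(\chi u)(\mathbf y)\,d\mathbf y,\qquad \mathbf x\in Q_{\delta_1/2}.$$
The function $P_2(\chi u)$ vanishes on $Q_{\delta_1}$. Hence $\mathcal Tu$ is smooth and $P_1\mathcal Tu=0$. By (ii), $\mathcal Tu=u$ on $\mathcal K$. By (iii) and (UC),
$$\mathcal Tu^i=u^i,\qquad i=0,\dots,n.\tag{4.1}$$

There are unique smooth functions $c_\alpha$ near $0$ such that
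$$\mathcal Tu=u+\sum_{|\alpha|\le k+2}c_\alpha\,\partial_x^\alpha u\qquad\text{for all }u\in V.\tag{4.2}$$
They vanish on $\mathcal K$ and do not depend on $\sigma$ or $\epsilon$. Define
$$N_j(\tau)=\max_{|\alpha|\ge j}\ \sup_{x_1\le\tau}|c_\alpha|.$$

**Step 2: the high-order coefficients are small.** Assume $H(\sigma,\epsilon)$ with $\epsilon\le\sigma$. We show that
$$N_{k+1}(\sigma+\epsilon)\le C\epsilon^{k+1-3\nu}\le C\epsilon^{4L+2}.\tag{4.3}$$

Fix $\mathbf x\notin\mathcal K$ with $x_1\le\sigma+\epsilon$. For $\mathbf y\in Q_{2\delta_1}$, we have $\psi\le5\epsilon+2|z|$. If $\delta_1$ is small, it follows that $m\le(\epsilon^2+|z|^2)/32$. Proposition 3.2 then gives
$$|K(\mathbf x;\mathbf y)|\le C(\epsilon h)^{-\nu}\exp\frac{\epsilon^2-3|z|^2}{32h},$$
with similar bounds for derivatives. Outside $\{|z|\le\epsilon,\ |h|\le\epsilon^2\}$, the extended kernel is therefore a smooth solution of $P_2^{\mathsf t}K=0$, bounded by $C\epsilon^{-3\nu}$.

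By integration by parts, we may replace $\chi$ in the formula for $\mathcal Tu(\mathbf x)$ by a parabolically scaled cutoff $\chi_\epsilon$. We take it equal to $1$ on $\{|z|\le2\epsilon,\ |h|\le2\epsilon^2\}$ and supported in $\{|z|\le3\epsilon,\ |h|\le3\epsilon^2\}$.

For $|\alpha|\ge k+1$, take $u\in V$ whose spatial $(k+2)$-jet at $\mathbf x$ is $(y-x)^\alpha/\alpha!$. These functions range over a bounded subset of $V$, and $\mathcal Tu(\mathbf x)=c_\alpha(\mathbf x)$. The equation $P_2u=0$ shows that $u$ vanishes at $\mathbf x$ to parabolic order $k+1$. Hence $|P_2(\chi_\epsilon u)|\le C\epsilon^{k-1}$, on a set of measure $O(\epsilon^{n+2})$. This proves (4.3).

**Step 3: descent.** We prove that for all small $\tau$,
$$\mathsf D(\tau)\le C\,N_{k+1}(\tau)^{1/2}.\tag{4.4}$$
All norms in this step are taken on $\{x_1\le\tau\}$, and we omit $\tau$. We use (3.2) with $\theta$ defined by $\theta^{k-1}=3/4$. Put
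$$\mathcal C=\sum_{|\alpha|\le k}c_\alpha\partial_x^\alpha,\qquad B=P_1-P_2,$$
$$\mathcal R=P_1(1+\mathcal C)-(1+\mathcal C)P_2=B+B\mathcal C+[P_2,\mathcal C].\tag{4.5}$$

The operator $\mathcal R$ is purely spatial, of order at most $k+2$. For $u\in V$, (4.2) gives
$$\mathcal Ru=-P_1\sum_{|\alpha|>k}c_\alpha\partial_x^\alpha u.$$
Since $V$ realizes every $(k+2)$-jet, the coefficients of $\mathcal R$ are $O(N_{k+1}^\theta)$. Thus (4.5) implies
$$\mathsf D\le CN_0^\theta.\tag{4.6}$$
By (4.1), (4.2) and the independence of the 1-jets of the $u^i$,
$$N_0\le CN_2.\tag{4.7}$$

For $2\le j\le k$, let $c_j(\mathbf x,\zeta)=\sum_{|\alpha|=j}c_\alpha(\mathbf x)\zeta^\alpha$. Consider the terms of order $j+1$ in (4.5). The operator $B$ has none, and those of $B\mathcal C$ are $O(N_0^{2\theta})$ by (4.6). We obtain, for bounded $\zeta$,
$$|a_2\zeta\cdot\nabla_xc_j(\mathbf x,\zeta)|\le C\big(N_j+N_{j+1}^\theta+N_0^{2\theta}\big).$$

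For real $\zeta$ with $|\zeta-e_1|\le1/4$, the first component of $a_2\zeta$ is at least $1/2$. Integrate backwards along this vector field, at fixed $t$, until $x_1=0$, where $c_j$ vanishes. This takes flow time at most $2\tau$. The values of a polynomial of degree $j$ on this ball of $\zeta$ control its coefficients, so
$$N_j\le N_{j+1}+C\tau\big(N_j+N_{j+1}^\theta+N_0^{2\theta}\big).$$
For small $\tau$, this gives $N_j+N_0^2\le C(N_{j+1}+N_0^2)^\theta$. Iterating from $j=2$ to $j=k$ and using (4.7),
$$N_0\le CN_{k+1}^{3/4}+CN_0^{3/2}.$$
Since $N_0(\tau)\to0$ as $\tau\to0$, the last term can be absorbed. Now (4.6) yields (4.4).

**Step 4: bootstrap.** By (4.3) and (4.4), there is $C_*$, independent of small $\sigma$ and of $\epsilon\le\sigma$, such that
$$H(\sigma,\epsilon)\quad\Longrightarrow\quad \mathsf D(\sigma+\epsilon)\le C_*\epsilon^{2L+1}.$$
Fix $\sigma>0$ so small that $C_*\sigma\le4^{-L}$. For $\epsilon/2\le e\le\epsilon$, we then have
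$$\mathsf D(\sigma+e)\le(\epsilon/2)^{2L}\le e^{2L}.$$
So $H(\sigma,\epsilon)$ implies $H(\sigma,\epsilon/2)$. Since $H(\sigma,\sigma)$ holds, induction gives $\mathsf D(\sigma)=0$. Thus $P_1=P_2$ near $0$. ∎

## 5. Proof of Theorem 1

**Matches.** A *match* on an open subset of $M_1^\circ\times I$ is a smooth time-preserving map $\Psi$ into $M_2^\circ\times I$, together with a smooth $\kappa>0$, such that
$$u_1^f(\mathbf x)=\kappa(\mathbf x)\,u_2^f(\Psi\mathbf x)\qquad\text{for all }f\in C_c^\infty(O\times(0,t)).\tag{5.1}$$

By Lemma 2.1, relation (5.1) determines $\Psi\mathbf x$ and $\kappa(\mathbf x)$. It also forces $\Psi$ to be an injective local diffeomorphism. Every match satisfies (1.1): the difference of the two sides is a spatial operator that annihilates all spatial 2-jets, again by Lemma 2.1.

By uniqueness, all matches combine into a maximal one. On $O\times I$ it is $(\mathrm{id},1)$. Let $\mathcal U$ be the set of points of its domain that can be joined to $O\times I$ by a path in the domain at constant time. This set is open. Lemma 2.2, (1.1) and (UC) give
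$$\begin{aligned}K(\mathbf x;\cdot)&=\kappa(\mathbf x)K_2(\Psi\mathbf x;\cdot)&&(\mathbf x\in\mathcal U),\\ \kappa(\mathbf y)^{-1}\Psi_{\mathbf y}^*K(\cdot\,;\mathbf y)&=K_1(\cdot\,;\mathbf y)&&(\mathbf y\in\mathcal U),\end{aligned}\tag{5.2}$$
where $\Psi_{\mathbf y}^*$ pulls back the density in the second variable.

**A frontier point.** Suppose that $\mathcal U\ne M_1^\circ\times I$. Some time slice of $\mathcal U$, say at $t=t_c$, has a boundary point in $M_1^\circ$. In a chart, choose a nearby point $x_c$ of that slice, and $\eta>0$ such that $\{x_c\}\times[t_c-\eta,t_c+\eta]\subset\mathcal U$. Increase $r$ until the ellipsoid
$$|x-x_c|^2/r^2+(t-t_c)^2/\eta^2\le1$$
first meets the complement of $\mathcal U$, at a point $\mathbf x_0=(x_0,t_0)$. Necessarily $x_0\ne x_c$. So near $\mathbf x_0$, the set $\mathcal U$ contains a set $\{\rho<0\}$ with $\rho(\mathbf x_0)=0$ and $d_x\rho(\mathbf x_0)\ne0$.

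**Common coordinates.** Choose $f_0,\dots,f_n\in C_c^\infty(O\times(0,t_0))$, with $f_0\ge0$ nonzero, such that the spatial 1-jets of the $u_1^{f_i}$ at $\mathbf x_0$ are independent. Write $u_j^i=u_j^{f_i}$.

For $t$ near $t_0$, the function $u_j^0$ is positive in the interior and has nonzero normal derivative at the boundary, by the strong maximum principle and Hopf's lemma. Hence
$$\Xi_j=(u_j^1/u_j^0,\dots,u_j^n/u_j^0,\ t)$$
is smooth up to the boundary, and $\Xi_1$ is a chart near $\mathbf x_0$. On $\mathcal U$ we have $\Xi_1=\Xi_2\circ\Psi$. Since $\Psi_t$ is a local isometry, the spatial Gram matrices $(\langle d_x\Xi_j^i,d_x\Xi_j^l\rangle_{g_j})_{i,l\le n}$ agree at matched points.

Let $\mathbf y_0$ be any limit point of $\Psi\mathbf x$ as $\mathbf x\to\mathbf x_0$ in $\mathcal U$. The Gram matrix of $\Xi_2$ is nonsingular at $\mathbf y_0$. At a boundary point, however, the equations $P_2(u_2^0\Xi_2^i)=P_2u_2^0=0$ give $\langle d_xu_2^0,d_x\Xi_2^i\rangle=0$ for every $i$, so the Gram matrix is singular there. Hence $\mathbf y_0$ is an interior point, and $\Xi_2$ is a chart near it.

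Passing to the limit in (5.1), with $\kappa=u_1^0/(u_2^0\circ\Psi)$, and using Lemma 2.1 shows that $\mathbf y_0$ is unique. Therefore
$$\Psi=\Xi_2^{-1}\circ\Xi_1,\qquad \kappa=u_1^0/(u_2^0\circ\Psi)$$
extend $\Psi$ and $\kappa$ smoothly from $\mathcal U$ to a neighbourhood of $\mathbf x_0$.

**Continuation.** Pull back $P_2$, $K_2$ and the second variable of $K$ by this extension. Then (1.1) and (5.2) give hypotheses (i) and (ii) of Theorem 3.1. The functions $u_1^i$ give (iii). Thus (1.1) holds near $\mathbf x_0$.

Every time slice of a suitable product neighbourhood of $\mathbf x_0$ meets $\{\rho<0\}$. By (UC), (5.1) holds on this neighbourhood. Hence $\mathbf x_0\in\mathcal U$, a contradiction.

So $\mathcal U=M_1^\circ\times I$. Exchanging the two manifolds gives an inverse match, and $\Psi$ is a diffeomorphism of the interiors.

**The boundary.** Each isometry $\Psi_t$ extends to the metric completions. It preserves the distance $r$ to the boundary and the gradient flow of $r$. In boundary normal coordinates it therefore has the form $(x',r)\mapsto(F(x',t),r)$. Evaluating at a fixed small $r>0$ shows that $F$ is smooth. So $\Psi$ and its inverse are smooth up to the boundary. By Hopf's lemma, $\kappa=u_1^0/(u_2^0\circ\Psi)$ is smooth and positive there as well. ∎

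## 6. Boundary measurements

### Proof of Theorem 2

We first determine the boundary jets, by a parabolic version of the argument of Lee and Uhlmann [LU].

**Normalization.** Apply time-preserving diffeomorphisms fixing the boundaries so that the boundary normal coordinates $(x',r)$ of $g_j(t)$ become independent of $t$. This is possible by isotopy extension. Then conjugate by positive functions, equal to $1$ on the boundary, to remove the first-order term in $\partial_r$. Near $\Gamma$,
$$P_j=\partial_t-\partial_r^2-a_j\nabla'\cdot\nabla'+b_j\cdot\nabla'+c_j.$$
The hypothesis becomes $\Lambda_1=\omega\Lambda_2+\omega_0$ for a smooth function $\omega_0$.

**Boundary jets.** Take boundary data $f=\chi(x',t)e^{i\phi}$, where $\chi$ is a cutoff and $\phi=\lambda x'\cdot\xi+\lambda^2\tau t$, with $\tau\ne0$ and $\lambda\to\infty$. With $R=\lambda r$, Taylor expansion gives
$$e^{-i\phi}P_je^{i\phi}\sim\sum_{k\ge0}\lambda^{2-k}L_{j,k},\qquad L_{j,0}=-\partial_R^2+\mu_j^2,$$
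where $\mu_j^2=i\tau+a_j|_{r=0}\,\xi\cdot\xi$ and $\operatorname{Re}\mu_j>0$.

Set $v_{j,0}=\chi e^{-\mu_jR}$. For $k\ge1$, solve
$$L_{j,0}v_{j,k}=-\sum_{l=1}^kL_{j,l}v_{j,k-l},\qquad v_{j,k}|_{R=0}=0,$$
in the class of polynomials in $R$ times $e^{-\mu_jR}$. Truncate the resulting series, cut it off in $r$, and correct the error by the $L^2$ regularity estimate. This gives the asymptotic expansion
$$\Lambda_jf\sim-e^{i\phi}\sum_k\lambda^{1-k}\partial_Rv_{j,k}|_{R=0}.$$
The leading term shows that $\mu_1=\omega\mu_2$. Hence $\omega=1$ and $a_1=a_2$ at $r=0$. Write $\mu=\mu_1=\mu_2$.

Let $a^{(k)},b^{(k)},c^{(k)}$ be the coefficients of $r^k$ in the Taylor series of the differences of the coefficients. Suppose that $L_{1,l}=L_{2,l}$ for $l<k$. Then $L_{1,k}-L_{2,k}$ is multiplication by
$$w_k=R^ka^{(k)}\xi\cdot\xi+iR^{k-1}b^{(k-1)}\cdot\xi+R^{k-2}c^{(k-2)},$$
where the last term is absent if $k=1$. Test the equation for $v_{1,k}-v_{2,k}$ against $e^{-\mu R}$. The data then show that
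$$\int_0^\infty w_ke^{-2\mu R}\,dR=\frac{k!\,a^{(k)}\xi\cdot\xi+2i\mu\,(k-1)!\,b^{(k-1)}\cdot\xi+4\mu^2(k-2)!\,c^{(k-2)}}{(2\mu)^{k+1}}$$
equals $\omega_0$ for $k=1$ and $0$ for $k\ge2$. For fixed $\xi$, varying $\tau$ gives infinitely many values of $\mu$. So each coefficient in the numerator vanishes, and $\omega_0=0$. By induction, the full jets of $P_1$ and $P_2$ agree on $\Gamma\times I$.

**A common cap.** Attach to both manifolds the region $\{-\beta(x')\le r\le0\}$, where $\beta\ge0$ is a small nonzero bump function supported in $\Gamma$. Let $O$ be its interior. Since the jets agree, the two operators have smooth extensions that coincide on $O$.

For a source $f$ in $O\times I$, the trace of $u_1^f$ on the original boundary is supported in $\operatorname{supp}\beta$. Replace $u_1^f$ inside $M_1$ by the $P_2$-solution in $M_2$ with the same trace. By causality and $\Lambda_1=\Lambda_2$, the Cauchy data match across the interface, so the result is $u_2^f$. Thus $u_1^f=u_2^f$ on $O\times I$.

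Theorem 1 gives an equivalence that is trivial on the cap. It therefore restricts to an equivalence of the original manifolds.

Finally, let $u_j$ be the solutions with any boundary value $f\in C_c^\infty(\Gamma\times I)$. Then $u_1-\kappa\,u_2\circ\Psi$ has zero Cauchy data on $\{\beta>0\}\times I$, so it vanishes by (UC). Thus $f=\kappa\,f\circ\Psi$ for all such $f$, which gives $\Psi=\mathrm{id}$ and $\kappa=1$ on $\Gamma\times I$. These properties persist when the normalization is undone. The original identity $\Lambda_1=\Lambda_2$ then gives $\partial_\nu\kappa=0$. ∎

### Proof of Corollary 3

In (c), divide the equation by $\varrho$. In each case the flux is a positive multiple of $\partial_\nu u$, so Theorem 2 applies. Since $P_j1=0$, (1.1) gives $P_1(\kappa-1)=0$, and (UC) gives $\kappa=1$. Let $Y=(d\Psi_t)^{-1}\partial_t\Psi_t$. The pullback of $\partial_t$ is $\partial_t-Y$.

(a) Since $\Psi_t$ is an isometry, (1.1) reduces to $Y=0$.

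(b) Let $J=|\det D\Psi_t|$. The first-order terms of (1.1) give $Y=-A_1\nabla\log J$. Liouville's formula then gives
$$\partial_tJ=\operatorname{div}(JY)=-\operatorname{div}(A_1\nabla J).\tag{6.1}$$
On $\Gamma$ we have $Y=0$, hence $\nabla J=0$. Let $\mathbf n$ be the Euclidean normal. The conclusion $\omega=1$ says that $A_1\mathbf n\cdot\mathbf n=A_2\mathbf n\cdot\mathbf n$ on $\Gamma$. Since $\Psi_t$ fixes $\Gamma$ and carries $A_1$ to $A_2$, this gives $J=1$ there. By (UC), $J\equiv1$, and so $Y=0$.

(c) The map $\Psi_t$ is a conformal self-map of the domain that fixes $\Gamma$ pointwise. It is the identity, by Liouville's theorem for $n\ge3$ and by holomorphic uniqueness for $n=2$. Thus $\varsigma_1/\varrho_1=\varsigma_2/\varrho_2$ and $\nabla\log\varsigma_1=\nabla\log\varsigma_2$. The flux is $\sqrt{\varsigma_j\varrho_j}\,\partial_\nu u$, so $\omega=1$ gives $\varsigma_1\varrho_1=\varsigma_2\varrho_2$ on $\Gamma\times I$. Together these identities give $\varsigma_1=\varsigma_2$ and $\varrho_1=\varrho_2$. ∎

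## 7. The fractional problem

In this section $s$ is the fractional exponent, and $U_j,K_j$ refer to $\mathcal H_j$ on $\mathbb R^n$.

### 7.1 The forward problem

The operator $\mathcal H=\mathcal H_j$ is maximal accretive on $L^2(\mathbb R^{n+1})$, and
$$(e^{-h\mathcal H}u)(t)=U(t,t-h)u(t-h),\qquad \mathcal H^su=\frac1{\Gamma(-s)}\int_0^\infty(e^{-h\mathcal H}u-u)\frac{dh}{h^{1+s}}.$$
This is the definition used in [BS] when $A$ is independent of time.

Let $\mathbb H^s$ be the space with norm $\|(1+|\xi|^2+|\tau|)^{s/2}\hat u\|_{L^2}$. The domain of $\mathcal H$ is $\mathbb H^2$. By Kato's theorems on fractional powers of maximal accretive operators [K], both $\mathcal H^{s/2}$ and its adjoint have domain $\mathbb H^s$. Moreover, for $\theta>0$, the form of $(\mathcal H+\theta)^s$ is bounded and coercive on $\mathbb H^s$. The integral formula also gives
$$\operatorname{Re}\langle(\mathcal H+\theta)^sv,v\rangle\ge\theta^s\|v\|^2.$$

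Let $\mathcal V$ be the closure of $C_c^\infty(\Omega\times I)$ in $\mathbb H^s$. Multiplication by $e^{\theta t}$ is an automorphism of $\mathcal V$, and $e^{-\theta t}\mathcal H^se^{\theta t}=(\mathcal H+\theta)^s$ as forms on $\mathcal V$. Choose $\theta^s>\|q\|_\infty$. The Lax–Milgram theorem then shows that $\mathcal H^s+q$ and its adjoint are isomorphisms $\mathcal V\to\mathcal V^*$.

Thus (1.2) has a unique solution $u_j=f+v_j$ with $v_j\in\mathcal V$. As in [BS], it is truncated at time $T$, which does not affect earlier times.

### 7.2 Recovering the semigroup

The next lemma adapts the moment argument of [FGKU].

**Lemma 7.1.** *Let $W\subset\Omega_e$ be open and nonempty, and let $w_1,w_2\in L^2(\mathbb R^{n+1})$ vanish for $t<0$. Suppose that $w_1=w_2$ and $\mathcal H_1^sw_1=\mathcal H_2^sw_2$ on $W\times I$. Then*
$$e^{-h\mathcal H_1}w_1=e^{-h\mathcal H_2}w_2\quad\text{on }W\times I,\text{ for all }h>0.$$
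*If also $A_1=A_2$ on $\mathbb R^n\times I$, then $w_1=w_2$ on $\mathbb R^n\times I$.*

*Proof.* For $\phi\in C_c^\infty(W\times I)$, put
$$F_\phi(h)=\langle e^{-h\mathcal H_1}w_1-e^{-h\mathcal H_2}w_2,\phi\rangle.$$
This function is smooth, vanishes for $h\ge T$, and satisfies $F_\phi'=-F_{\mathcal H_1^*\phi}$.

For almost every $t'\in I$, the function $U_1(t,t')w_1(t')-U_2(t,t')w_2(t')$ solves a single parabolic equation in $W\times(t',T)$, with zero initial value there. The localized, exponentially weighted energy estimate therefore gives $|F_\phi(h)|\le Ce^{-c/h}$.

The hypothesis says that $\int_0^\infty F_\phi(h)h^{-1-s}\,dh=0$. Replacing $\phi$ by $(\mathcal H_1^*)^k\phi$ and integrating by parts gives
$$\int_0^\infty F_\phi(h)\,h^{-1-s-k}\,dh=0,\qquad k\ge0.$$
Hence $\int_0^\infty F_\phi(h)h^{-1-s}e^{i\zeta/h}\,dh$ is holomorphic in a strip around the real axis and vanishes to infinite order at $\zeta=0$. By Fourier uniqueness in the variable $1/h$, $F_\phi=0$.

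If $A_1=A_2$, then for almost every $t'$ the solution $U_1(t,t')(w_1-w_2)(t')$ vanishes on $W\times(t',T)$. It vanishes identically by (UC). Letting $t\downarrow t'$ proves the last assertion. ∎

### 7.3 Proof of Theorem 4

**Separating $A$ from $q$.** Fix $f\in C_c^\infty(W_1\times I)$ and use the exterior data $f_\tau=e^{i\tau t}f$. On $\Omega\times I$,
$$\mathcal H_j^sf_\tau(x,t)=\frac1{\Gamma(-s)}\int_0^t\!\!\int\frac{K_j(x,t;y,t')}{(t-t')^{1+s}}\,e^{i\tau t'}f(y,t')\,dy\,dt'.$$
The kernel is bounded by the Gaussian estimate, because the spatial support of $f$ is separated from $\Omega$. By the Riemann–Lebesgue lemma and dominated convergence, this function tends to zero in $L^2(\Omega\times I)$ as $\tau\to\infty$. The corresponding solutions of (1.2) therefore satisfy $e^{-i\tau t}u_j\to f$ in $L^2$.

Apply Lemma 7.1 to $u_1,u_2$ on $W_2$, and use
$$e^{-h\mathcal H_j}e^{i\tau t}=e^{i\tau(t-h)}e^{-h\mathcal H_j}.$$
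In the limit, $e^{-h\mathcal H_1}f=e^{-h\mathcal H_2}f$ on $W_2\times I$. Thus $K_1=K_2$ for $x\in W_2$, $y\in W_1$ and $0<t'<t<T$. By (UC) in each variable, this holds for all $x,y\in\Omega_e$.

**Recovering $A$.** Take a ball $B\supset\overline\Omega$ and put $O=B\setminus\overline\Omega$. Choose $\chi\in C_c^\infty(B)$ equal to $1$ near $\overline\Omega$. For $F\in C_c^\infty(O\times I)$, let $w_1$ solve $\mathcal H_1w_1=F$ in $B\times I$ with zero initial and boundary data.

The function $\mathcal H_1(\chi w_1)$ is supported over $\Omega_e$. Let $\tilde w$ solve $\mathcal H_2\tilde w=\mathcal H_1(\chi w_1)$ on $\mathbb R^n\times I$ with zero initial value. By equality of the kernels, $\tilde w=\chi w_1$ on $\Omega_e\times I$.

Hence $w_2=\tilde w+(1-\chi)w_1$ solves the Dirichlet problem $\mathcal H_2w_2=F$ in $B\times I$, and $w_2=w_1$ on $O\times I$. Theorem 1 gives an equivalence on $\overline B\times I$ that is trivial on $O\times I$.

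As in Corollary 3, (UC) gives $\kappa=1$. The Jacobian solves (6.1) and equals $1$ on $O\times I$, so it equals $1$ everywhere. Thus $\Psi_t$ preserves volume and is independent of $t$. Extend it by the identity outside $B$. It satisfies the asserted relation between $A_1$ and $A_2$.

**Recovering $q$.** Composition with $\Psi$ is unitary, preserves $\mathcal V$, and intertwines the propagators at times in $I$. We may therefore assume that $A_1=A_2$ on $\mathbb R^n\times I$.

By Lemma 7.1, $u_1=u_2$ for each $f$. Subtracting the equations gives $(q_1-q_2)v_1=0$ in $\Omega\times I$. Let $\phi\in\mathcal V$ solve
$$((\mathcal H_1^*)^s+q_1)\phi=q_1-q_2\quad\text{in }\Omega\times I.$$
Then, for every $f\in C_c^\infty(W_1\times I)$,
$$0=\langle v_1,q_1-q_2\rangle=\langle(\mathcal H_1^s+q_1)v_1,\phi\rangle=-\langle f,(\mathcal H_1^*)^s\phi\rangle.$$
So $\phi$ and $(\mathcal H_1^*)^s\phi$ both vanish on $W_1\times I$. Lemma 7.1, with time reversed, gives $\phi=0$. Therefore $q_1=q_2$. ∎
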